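\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}

\title{Invariant Subvarieties with Large Fibers over Moduli Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an invariant subvariety of any stratum of translation surfaces is a locus of covers of a stratum as soon as the fibers of its projection to the moduli space of curves have dimension at least two modulo scaling. In particular, Mirzakhani's conjecture holds in rank greater than $2g-n$ in every stratum of genus $g$ with $n$ zeros. When the fibers are lines, we show that the subvariety comes from a Hurwitz-Hecke construction for a finite reflection group, and that the same conclusion can fail only in rank two.
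\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\cM_g$ be the space of pairs $(X,\omega)$, where $X$ is a Riemann surface of genus $g\geq 2$ and $\omega$ is a nonzero holomorphic $1$-form, and let $\pi:\Omega\cM_g\to\cM_g$ forget $\omega$. The forms with $n$ zeros, of orders $k_1,\dots,k_n$, make up a stratum $\cH(k_1,\dots,k_n)$, on which $\mathrm{GL}^+(2,\bR)$ acts.

By Eskin-Mirzakhani \cite{EM}, Eskin-Mirzakhani-Mohammadi \cite{EMM}, and Filip \cite{Fi1,Fi2}, every orbit closure is an algebraic variety that is locally cut out by real linear equations in period coordinates. These varieties are called \emph{invariant subvarieties}. The \emph{rank} of one is half the dimension of the image of its tangent space in absolute cohomology, and its \emph{rel} is the dimension of the kernel \cite{Wr}.

Call an invariant subvariety \emph{standard} if it is a component of a stratum or consists of the holonomy double covers of a component of a stratum of quadratic differentials. Say that $\cM$ is a \emph{locus of covers} of $\cM'$ if its generic surface is a translation cover of a generic surface of $\cM'$. (The possible branch loci are the subject of Apisa-Wright \cite{AW1}.) Call $\cM$ \emph{trivial} if it is a locus of covers of a standard subvariety, and \emph{primitive} if its generic surface is not a translation cover of degree greater than one.

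Mirzakhani conjectured that invariant subvarieties of rank at least two are trivial. There are counterexamples in rank two \cite{MMW,EMMW} (see also \cite{DR}), which Apisa \cite{Ap2} recovered from Hurwitz spaces by his \emph{Hurwitz-Hecke construction}. In rank at least three the conjecture is open. The established cases include
\begin{enumerate}
\item genus two \cite{Mc} and genus three (see \cite{Ap3} and its references),
\item hyperelliptic components of strata \cite{Ap1}, and
\item rank at least $\frac g2+1$, in any stratum \cite{MW,AW2}.
\end{enumerate}

We will study an invariant subvariety $\cM$ through its projection to $\cM_g$. Set
\[ \delta(\cM):=\dim\cM-\dim\pi(\cM)-1. \]
This is the dimension of the generic fiber modulo scaling. Our main result places no restriction on the genus or the stratum.

\begin{thm}\label{T:Main}
Every invariant subvariety with $\delta(\cM)\geq 2$ is trivial.
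\end{thm}

Equivalently, if the orbit closure $\cM$ of $(X,\omega)$ is not trivial, then the closure in $\cM_g$ of the Teichm\"uller disk of $(X,\omega)$ has dimension $\dim\cM-1$ or $\dim \cM-2$. The bound is sharp, since the pentagon locus of \cite{EMMW} in $\cH(1^6)$ is nontrivial and has $\delta=1$.

\begin{cor}\label{C:Rank}
An invariant subvariety of $\cH(k_1,\dots,k_n)$ whose rank is at least
\[ 2g-n+1=3+\sum_{i=1}^n(k_i-1) \]
is trivial.
\end{cor}

This improves on (3) whenever $n>\frac{3g}{2}$. The threshold depends only on the multiple zeros. For instance, it equals $5$ for $\cH(2,2,1^{2g-6})$ and for $\cH(3,1^{2g-5})$ in every genus.

When $\delta=1$ the fibers are curves. If they are lines in $\bP H^{1,0}(X)$, we prove a converse to the Hurwitz-Hecke construction. After passing to a primitive quotient, either Theorem \ref{T:Main} applies or the absolute tangent space is cut out by Hecke operators for a finite reflection group. This leads to the following.

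\begin{thm}\label{T:Lines}
Suppose that $\delta(\cM)=1$ and that the generic fibers are lines. Then $\cM$ is trivial, unless it has rank two and is a locus of covers of a subvariety of rel two in $\cH(1^6)$ or of rel three in $\cH(1^8)$.
\end{thm}

These results fall short of the full conjecture. They say nothing when $\delta=0$, which is always the case in minimal strata. They also leave open the case of one-dimensional fibers along which a multiple zero moves.

\vspace{1mm}

\noindent\textbf{Earlier work.} The closest work is that of Yang \cite{Ya}, who used the fibers of $\pi$ to prove that $\mathrm{rank}\leq\mathrm{rel}+1+\sum(k_i-1)$. Lemma \ref{L:Fibers} is essentially due to Yang, as is the case of Lemma \ref{L:Rauch}(1) in which $\xi$ is holomorphic. The latter is a form of Rauch's variational formula. The vertical tangent space of a stratum was described by M\"oller \cite{Mo}. Linear systems were used to study totally geodesic subvarieties by Benirschke \cite{Be}, and moving marked points were used to produce covering maps by Apisa-Wright \cite{AW1}. The comparison of tangent planes in Lemma \ref{L:OnePair} is a device from Lie's theory of surfaces of double translation.

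\section{The tangent space and the fibers}\label{S:Fibers}

Let $\cM\subseteq\cH(k_1,\dots,k_n)$ be an invariant subvariety of rank $r$. We pass to a level cover of $\cM_g$ without changing notation. A point of $\cM$ is \emph{generic} if it avoids a suitable countable union of proper subvarieties. In particular, it is a smooth point with dense orbit.

Consider the tuples $(X,\omega,p_1,\dots,p_n)$ where $(X,\omega)$ lies in the closure of $\cM$ in $\Omega\cM_g$ and $\mathrm{div}\,\omega=\sum k_ip_i$. Let $\tM$ be the normalization of a component of this space that dominates $\cM$. It is finite over the closure of $\cM$. Let $\Delta\subset\tM$ be the divisor where two of the $p_i$ coincide.

Over $\tM-\Delta$, set $\Sigma:=\{p_1,\dots,p_n\}$. The tangent space $T$ is a flat real subbundle of $H^1(X,\Sigma;\bC)$. Let $\pr$ be the projection to $H^1(X;\bC)$. A function $c\in\bC^\Sigma$ determines the relative class $\gamma\mapsto c(\partial\gamma)$. Set
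\[ R:=\{c\in\bC^\Sigma: \text{the class of $c$ lies in $T$}\},\qquad U:=\pr(T)\cap H^{1,0}(X). \]
The space $R$ is defined over $\bR$, contains the constants, and is the same at all points of $\tM-\Delta$. We will use the following.

\begin{thm}[Filip]\label{T:Filip}
We have $\pr(T)=U\oplus\overline U$, and the relative class of every $\eta\in U$ belongs to $T$.
\end{thm}

The first claim is from \cite{Fi1} and the second is \cite[Theorem 4.2]{Fi2}; see \cite[Lemma 2.1]{Ya}. Thus $\dim U=r$ and $T=U\oplus\overline U\oplus R/\bC$.

Fix a generic point $(X,\omega)$. Let $F$ be the component through it of the fiber of $\tM/\bC^\times$ over $X$. This is a projective variety of dimension $\delta(\cM)$ with morphisms $p_i:F\to X$. Write $\omega_s$ for the form given by $s\in F$, which is defined up to scale. Say that the zero $p_i$ \emph{moves} if $p_i$ is nonconstant. Set
\[ U_0:=\{\eta\in U:\ord_{p_i}\eta\geq k_i-1\text{ for all }i\}. \]

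\begin{lem}\label{L:Fibers}
The space $U$ is constant along $F$, and the tangent space to $F$ at $\omega$ is $U_0/\bC\omega$. A zero $p_i$ is constant if and only if all forms in $U_0$ vanish there to order $k_i$. If $w$ is tangent to $F-\Delta$ and $\eta\in U$, then $\big((p_i^*\eta)(w)\big)_i\in R$.
\end{lem}

\begin{proof}
The first claim holds since $\pr(T)$ is flat and $X$ is fixed. A first order deformation $\omega+\epsilon\eta$ on $X$ stays in the stratum exactly when $\ord_{p_i}\eta\geq k_i-1$ for all $i$. It moves $p_i$ exactly when equality holds, and the derivative of its periods is the relative class of $\eta$. With Theorem \ref{T:Filip}, this gives the next two claims. Finally, the relative class of $\eta$ lies in $T$ at every point of $F-\Delta$, and its derivative along $w$ is the class of the indicated function.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Rank} given Theorem \ref{T:Main}:]
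By Lemma \ref{L:Fibers}, $\delta(\cM)=\dim U_0-1\geq r-1-\sum(k_i-1)\geq 2$.
\end{proof}

By Lemma \ref{L:Fibers} and Bertini's theorem, when $\delta(\cM)=1$ the fibers are lines if and only if no multiple zero moves. Note also that $r\geq\delta(\cM)+1$.

\begin{lem}\label{L:Primitive}
If $r\geq2$, then $\cM$ is a locus of covers of a primitive invariant subvariety $\cM'$ of rank $r$ with $\delta(\cM')\geq\delta(\cM)$. If $\delta(\cM')=1$ and the fibers of $\cM$ are lines, then so are those of $\cM'$.
\end{lem}

\begin{proof}
Choose a translation cover $(X,\omega)\to(Y,\omega')$ of maximal degree. Since $(X,\omega)$ is generic, this cover deforms, with constant topological type, over a neighborhood in $\cM$. So $\pr(T)$ is pulled back from $Y$, which therefore has genus at least two. The quotients form a constructible set that is locally real linear in period coordinates. Its closure is an invariant subvariety $\cM'$ (see \cite[Theorem 5.1]{MMW}), which is primitive by maximality of the degree.

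The space $U$ is the pullback of its analogue on $Y$. Now $U_0$ consists of the $\eta\in U$ for which $\eta/\omega$ has at most simple poles, and the moving zeros are the poles of these functions. A function on $Y$ has at most simple poles if its pullback does. Moreover, the preimages of a multiple zero are multiple zeros. Both claims follow.
\end{proof}

Let $U^\perp$ be the orthogonal complement of $U$ in $H^{1,0}(X)$, and let $R^\perp\subset\bC^\Sigma$ be the annihilator of $R$. For $a\in\bC^\Sigma$ with sum zero, let $\xi_a$ be the meromorphic form with at most simple poles on $\Sigma$, with residues $a$, and with $\int_X\xi_a\wedge\overline\theta=0$ for all holomorphic $\theta$. It is a combination of derivatives of the Green's function of $X$. So, in a coordinate disk, $\xi_a$ differs from $\sum_i a_i\,du/(u-u(p_i))$ by a holomorphic form that stays bounded when the poles move or collide. Set
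\[ W:=U^\perp\oplus\{\xi_a:a\in R^\perp\}. \]
Consider the duality between $H^1(X,\Sigma)$ and $H^1(X-\Sigma)$. A form $\xi$ with simple poles on $\Sigma$ pairs with the relative class of a smooth closed form $\alpha$ to give $\int_X\alpha\wedge\xi$. Its pairing with $c\in\bC^\Sigma$ is $\pm2\pi i\sum c_i\Res_{p_i}\xi$. Hence $W$ annihilates $T$.

\begin{lem}\label{L:Rauch}
Fix a point of $\tM-\Delta$ with form $\omega$, and let $c\in R$ and $\eta\in U$.
\begin{enumerate}
\item For all $\xi\in W$, we have $\sum_i c_i\Res_{p_i}(\eta\xi/\omega)=0$.
\item Suppose that $\eta$ extends to a local holomorphic section of $U$ that vanishes to order $k_i$ at $p_i$ whenever $c_i\neq0$. Then there is a form $\dot\eta\in U$ that agrees with $-c_i\,d(\eta/\omega)$ at each such point $p_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(X_t,\omega_t)\in\cM$ have periods $[\omega]+tc$, and let $\eta_t$ be a holomorphic section of $U$ extending $\eta$. Outside small disks around the zeros, identify $X_t$ with $X$ so that $\omega_t=\omega$. Let $\dot\eta$ be the derivative of $\eta_t$ at $t=0$.

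In the $i$th disk choose a coordinate $w$ on $X_t$ with $\omega_t=d(w^{k_i+1})$, and write $\eta_t=d\Phi(w,t)$ with $\Phi(0,t)=0$. The identification keeps $w^{k_i+1}+tc_i$ fixed. So $\dot\eta$ extends meromorphically over the disk, and
\begin{equation}\label{E:Variation}
\dot\eta=d\left(\partial_t\Phi-c_i\,\eta/\omega\right).
\end{equation}
Let $\chi$ be a smooth function supported in the disks and equal to $c_i$ near $p_i$. By Equation \ref{E:Variation}, the form $\alpha:=\dot\eta+d(\chi\eta/\omega)$ is smooth and represents the derivative of the relative class of $\eta_t$. This derivative lies in $T$ by Theorem \ref{T:Filip}. Hence $\int_X\alpha\wedge\xi=0$. By Stokes' theorem, the integral is $\pm2\pi i$ times the sum in (1).

Under the hypothesis of (2), Equation \ref{E:Variation} shows that $\dot\eta$ is holomorphic and takes the stated values. Its absolute class lies in $\pr(T)$, so $\dot\eta\in U$.
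\end{proof}

Let $\Delta^\circ$ be the dense open subset of $\Delta$ on which $\tM$ and $\Delta$ are smooth and the pattern of coincidences among the $p_i$ is locally constant. Since $X$ is generic, $F$ meets $\Delta-\Delta^\circ$ in codimension at least two. Near a point of $\Delta^\circ$, a \emph{short arc} is a path that joins two colliding zeros inside a small disk.

\begin{lem}\label{L:Collision}
Near a point of $\Delta^\circ$, the linear functionals on $T$ given by the short arcs span a space of dimension at most one.
\end{lem}

\begin{proof}
Trivialize relative cohomology on a sector of $\tM-\Delta$ adjacent to the point. Let $A\subseteq H^1(X,\Sigma)$ be the annihilator of the short arcs. It is the cohomology of the limiting surface relative to its zeros. Locally, $\Delta^\circ$ maps with finite fibers to a fixed stratum. The periods of its points are limits of periods of points in the sector, so they lie in $T\cap A$. Therefore $\dim(T\cap A)\geq\dim\Delta=\dim T-1$.
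\end{proof}

\begin{lem}\label{L:Involution}
Suppose that $\cM$ is primitive and that $X$ has an involution $\iota$ with $\iota^*\omega=-\omega$. Then $T$ is contained in the $(-1)$-eigenspace of $\iota$ on $H^1(X,\Sigma)$. If equality holds, then $\cM$ is standard.
\end{lem}

\begin{proof}
Since $(X,\omega)$ has dense orbit, $\cM$ is contained in a standard subvariety of holonomy double covers. The tangent space of the latter is the $(-1)$-eigenspace of an involution negating $\omega$. This involution is $\iota$, since otherwise its composition with $\iota$ would be a nontrivial translation automorphism.
\end{proof}

\section{Independent zeros and the proof of Theorem \ref{T:Main}}\label{S:Independent}

We keep the notation of Section \ref{S:Fibers}. By Lemma \ref{L:Primitive}, Theorem \ref{T:Main} is a consequence of the following, which is the main result of this section.

\begin{prop}\label{P:Main}
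If $\cM$ is primitive and $\delta(\cM)\geq2$, then $\cM$ is standard.
\end{prop}

We assume these hypotheses for the rest of the section. Note that $r\geq3$. Let $\psi:X\to\bP U^*$ be the map given by $U$. Let $C$ be the normalization of its image and let $h:X\to C$ be the induced map.

Say that a pair of zeros is \emph{independent} if $(p_i,p_j):F\to X\times X$ is surjective. A form is determined up to scale by its divisor, so $(p_1,\dots,p_n):F\to X^n$ is finite. At a general point of $F$, the differentials $dp_i$ therefore span a space of dimension at least two. Consequently, \emph{every moving zero belongs to an independent pair.}

Fix an independent pair $(p_i,p_j)$. The divisor $\{p_i=p_j\}\subset F$ maps onto the diagonal, so it has a component $E$ on which $p_i$ is nonconstant. Let $s_0$ be a general point of $E$. Then $s_0\in\Delta^\circ$, and $q:=p_i(s_0)$ is a general point of $X$. In particular, $h$ is unramified over $h(q)$, this fiber contains no base point of $U$, and $\psi$ is an immersion at $q$.

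The short arc from $p_i$ to $p_j$ is nonzero on $T$, since some form in $U$ does not vanish at $q$. Suppose that $(p_k,p_l)$ is any pair of distinct zeros that collide at $s_0$. By Lemma \ref{L:Collision} and Theorem \ref{T:Filip}, there is a constant $\lambda\in\bR$ so that
\begin{equation}\label{E:Chords}
\int_{p_k(s)}^{p_l(s)}\eta=\lambda\int_{p_i(s)}^{p_j(s)}\eta
\end{equation}
for all $\eta\in U$ and all $s$ near $s_0$, where the integrals are along short arcs.

\begin{lem}\label{L:Degree}
Either $h$ has degree one, or it has degree two and its deck involution $\iota$ negates every form in $U$.
\end{lem}

\begin{proof}
Let $q'$ be a point with $h(q')=h(q)$, and let $\tau$ be the germ of deck transformation taking $q$ to $q'$. Ratios of forms in $U$ are functions on $C$, and $\omega_s\in U$. So $\tau p_i(s)$ and $\tau p_j(s)$ are zeros of $\omega_s$, and they collide at $q'$. By Equation \ref{E:Chords}, there is a real $\lambda$ so that $\int_{p_i(s)}^{p_j(s)}(\tau^*\eta-\lambda\eta)=0$ for all $\eta\in U$. By independence the endpoints fill an open subset of $X\times X$, so $\tau^*\eta=\lambda\eta$.

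Regard $\eta$ as a multivalued form on $C$. Some element of the finite monodromy group of $h$ takes the branch at $q$ to the branch at $q'$, that is, multiplies it by $\lambda$. Hence $\lambda=\pm1$. Identifying the sheets on which the branches of $\omega$ agree gives a translation cover from $X$ to a curve of degree at most two over $C$. It is an isomorphism since $\cM$ is primitive.
\end{proof}

In the first case set $W^-:=W$. In the second case, Lemma \ref{L:Involution} shows that $T$ is anti-invariant. So $W$ is preserved by $\iota$, and we let $W^-$ be its anti-invariant part. In either case, it suffices to prove that $W^-=0$. Indeed, $T$ is then all of $H^1(X,\Sigma)$, or all of its $(-1)$-eigenspace.

\begin{lem}\label{L:OnePair}
The only zeros that collide at $s_0$ are the pair $(p_i,p_j)$ and, if $h$ has degree two, its image under $\iota$.
\end{lem}

\begin{proof}
Suppose first that $r=3$. Then $F$ maps onto $\bP U$, so the moving zeros are simple and the others are base points of $U$. The form $\omega_{s_0}$ corresponds to the tangent line to the plane curve $\psi(X)$ at the general point $\psi(q)$. By biduality, this line has just one point of tangency, which is simple. It also avoids the singular points of $\psi(X)$ and the images of the base points of $U$ and of the ramification points of $h$. The claim follows.

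Suppose now that $r\geq4$, and let $(p_k,p_l)$ be a colliding pair. Let $\Psi$ be the tautological $U^*$-valued $1$-form on $X$, whose projectivization is $\psi$. Differentiating Equation \ref{E:Chords} gives
\[ p_l^*\Psi-p_k^*\Psi=\lambda\,(p_j^*\Psi-p_i^*\Psi). \]
Suppose that $\lambda=0$. Distinct constant zeros cannot collide, so one of $p_k,p_l$ moves. Then both move and $\psi p_k=\psi p_l$. By Lemma \ref{L:Degree}, $p_l=\iota p_k$. Thus $p_l^*\Psi=-p_k^*\Psi$ and hence $p_k^*\Psi=0$, which is a contradiction.

So $\lambda\neq0$. At a general point of $F$ near $s_0$, the right side is a linear map onto the plane in $U^*$ spanned by $\psi(p_i)$ and $\psi(p_j)$. Therefore $\psi(p_k)$ and $\psi(p_l)$ span the same plane. The curve $\psi(X)$ is nondegenerate in a projective space of dimension at least three. By the trisecant lemma \cite[Chapter III, \S1]{ACGH}, a general secant meets it in only two points. Hence $\{hp_k,hp_l\}=\{hp_i,hp_j\}$. The claim follows since $h$ is unramified over $h(q)$.
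\end{proof}

\begin{lem}\label{L:Residues}
If $\xi_a\in W^-$, then $a_i=a_j=0$. If $\xi\in W^-$ is independent of $s$ and has no pole at $q$, then $\xi$ vanishes at $q$.
\end{lem}

\begin{proof}
By independence, there is a tangent vector to $F-\Delta$ along which $p_i$ is stationary and $p_j$ is not. Lemma \ref{L:Fibers} then gives $c\in R$ with $c_i=0$ and $c_j\neq0$. If $h$ has degree two, then $c$ is anti-invariant.

Let $\xi$ be either of the forms in the statement. Apply Lemma \ref{L:Rauch}(1) at $\omega_s$, with $\eta$ in a bounded subset of $U$, and let $s\to s_0$. The terms coming from zeros that do not collide stay bounded. If $h$ has degree two, then the terms at $p_j$ and $\iota p_j$ are equal. So Lemma \ref{L:OnePair} gives
\begin{equation}\label{E:Bounded}
\Res_{p_j}(\eta\xi/\omega_s)=O(1).
\end{equation}

Choose a local coordinate $u$ with $u(p_i)=0$, and set $\epsilon:=u(p_j)$ and $K:=k_i+k_j$. Then $\omega_s$ is $u^{k_i}(u-\epsilon)^{k_j}du$ times a unit, which has a nonzero limit as $s\to s_0$. For $\alpha\geq0$, $\beta\geq1$, and a bounded family of holomorphic functions $\varphi$,
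\[ \Res_{u=\epsilon}\frac{\varphi(u)\,du}{u^\alpha(u-\epsilon)^\beta}=\binom{-\alpha}{\beta-1}\varphi(0)\,\epsilon^{1-\alpha-\beta}+O(\epsilon^{2-\alpha-\beta}). \]

For $m\in\{0,1\}$, we may choose $\eta=(u^m+O(u^{m+1}))du$, since $\psi$ is an immersion at $q$. We have $\xi_a=\big(\frac{a_i}{u}+\frac{a_j}{u-\epsilon}+O(1)\big)du$. Up to a factor with a nonzero limit, the left side of Equation \ref{E:Bounded} is therefore
\[ \left(a_i\binom{K-m-1}{k_j-1}-a_j\binom{K-m-1}{k_j}\right)\epsilon^{m-K}+O(\epsilon^{m-K+1}). \]
Since $m<K$, the leading coefficient vanishes. That is, $k_ja_i=(k_i-m)a_j$. This holds for both $m=0$ and $m=1$, so $a_i=a_j=0$.

For the second claim take $m=0$. The left side of Equation \ref{E:Bounded} is now a nonzero multiple of $(\xi/du)(q)\,\epsilon^{1-K}$, up to an error $o(\epsilon^{1-K})$. Since $K\geq2$, the form $\xi$ vanishes at $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Main}:]
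Suppose that $\xi_a\in W^-$. Every moving zero belongs to an independent pair, so $a$ is supported on the constant zeros by Lemma \ref{L:Residues}. Thus every element of $W^-$ is independent of $s$. By Lemma \ref{L:Residues} again, every element of $W^-$ vanishes at the general point $q$ of $X$. Hence $W^-=0$.
\end{proof}

\section{Pencils and reflection groups}\label{S:Pencils}

In this section and the next, $\cM$ is primitive, $\delta(\cM)=1$, and the fibers are lines. Write $U_0=\langle\omega,f\omega\rangle$, where $f:X\to\bP^1$ has degree $N\geq2$. The forms in the fiber are $\omega$ and $\omega_s=(f-s)\omega$ for $s\in\bC$. The zero set of $\omega_s$ is $B\cup f^{-1}(s)$, where $B$ is the set of constant zeros. Call $x\in\bC$ \emph{bad} if it is a critical value of $f$ or if $B_x:=B\cap f^{-1}(x)$ is nonempty.

Let $G$ be the monodromy group of $f$, and let $g_x$ be the local monodromy at $x$. Since $T$ is flat along the line, $R$ is $G$-invariant. Averaging over $G$ gives
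\[ R=V\oplus R^G, \]
where $V$ consists of the functions in $R$ that vanish on $B$ and have sum zero on $f^{-1}(s)$. The space $V$ is defined over $\bR$. Set $D:=\dim V$.

Let $\Pi$ be the orthogonal projection from functions on $f^{-1}(s)$ onto $V$. It commutes with $G$, so it is a linear combination of the Hecke correspondences given by the components of $X\times_{\bP^1}X$. It acts on meromorphic forms $\xi$ through the values of $\xi/df$ on fibers. This action is self-adjoint, and it does not create a pole in a fiber where $\xi$ has none. Say that $\xi$ has \emph{type $V$} if $\Pi\xi=\xi$.

\begin{lem}\label{L:Hecke}
The holomorphic forms of type $V$ are exactly the elements of $U$.
\end{lem}

\begin{proof}
Let $\eta\in U$. By Lemma \ref{L:Fibers}, the function equal to $\eta/df$ on $f^{-1}(s)$ and to zero on $B$ lies in $R$. Its sum is zero, since there are no holomorphic forms on $\bP^1$. So $\eta$ has type $V$.

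Let $\xi\in U^\perp$ and $c\in V$. Apply Lemma \ref{L:Rauch}(1) at $\omega_s$ with $\eta=\omega$. This gives $\sum_{f(p)=s}c_p(\xi/df)(p)=0$, so $\Pi\xi=0$.
\end{proof}

Thus $\pr(T)$ is the image of $\Pi$, as in the Hurwitz-Hecke construction. For $p\in f^{-1}(s)$, let $e_p$ be the indicator function of $p$ and set $v_p:=\Pi e_p$. These real vectors form a $G$-orbit $O$ that spans $V$, and $c_p=\langle c,v_p\rangle$ for $c\in V$. Identifying $p$ and $p'$ whenever $v_p=v_{p'}$ defines a quotient of $X$ to which $\omega$ descends. By primitivity, the $v_p$ are distinct. We identify $f^{-1}(s)$ with $O$, and note that $G$ acts faithfully on $V$.

Call $O$ \emph{standard} if it is a regular simplex or the union of an orthogonal basis and its negative. We call the latter a \emph{cross-polytope}. Equivalently, $V$ consists of all functions with sum zero, or $O=-O$ and $V$ consists of all odd functions. The main result of this section is the following.

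\begin{prop}\label{P:Reflection}
Every nontrivial $g_x$ acts on $V$ as a reflection. If $O$ is standard, then $\cM$ is standard. If $O$ is not standard, then $B$ is empty.
\end{prop}

\begin{lem}\label{L:BadPoints}
If $x$ is bad, then one of the following holds.
\begin{enumerate}
\item[(a)] $g_x$ is trivial and $B_x\subseteq\{v,-v\}$ for some $v\in O$.
\item[(b)] $g_x$ is a reflection. Moreover, $B_x$ is either empty or is a single ramification point of $f$, corresponding to a cycle $\{v,-v\}$ of $g_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $F$ is a curve, the points of $F$ over $\omega_x$ lie in $\Delta^\circ$. As $s\to x$, each $p\in f^{-1}(s)$ is joined by a short arc to $g_xp$. If $p$ tends to a point of $B$, it is also joined to that point. On $V$, these arcs give the functionals dual to $v_p-g_xv_p$ and to $v_p$. By Lemma \ref{L:Collision}, all of these vectors lie on one line. The claim follows since $g_x$ is orthogonal and all vectors in $O$ have the same nonzero length.
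\end{proof}

\begin{lem}\label{L:BaseRel}
Suppose that $g_x$ is trivial and that $u\in V$, which we view as a function on $f^{-1}(x)$. Then the function equal to $u$ on $B_x$ and to zero at all other zeros belongs to $R$.
\end{lem}

\begin{proof}
Let $a\in R^\perp$. Let $\xi_{a,s}$ be the associated form at $\omega_s$, and set $\zeta_s:=\Pi\xi_{a,s}$. The restriction of $a$ to $f^{-1}(s)$ annihilates $V$, so $\zeta_s$ has no poles on $f^{-1}(s)$. For $s'$ near $s$, the difference $\zeta_s-\zeta_{s'}$ is therefore holomorphic of type $V$. It is orthogonal to $U$, by the normalization of $\xi_a$ and the self-adjointness of $\Pi$. By Lemma \ref{L:Hecke}, it is zero. So $\zeta:=\zeta_s$ is locally independent of $s$.

Apply Lemma \ref{L:Rauch}(1) at $\omega_s$ with $c\in V$, $\eta=\omega$, and $\xi=\xi_{a,s}$. This gives
\[ 0=\sum_{f(p)=s}c_p\Res_p\frac{\xi_{a,s}}{f-s}=\sum_{f(p)=s}c_p\,\frac{\zeta}{df}(p). \]
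Since $\zeta$ has type $V$, it vanishes on $f^{-1}(s)$ for an open set of $s$. Hence $\zeta=0$. Pairing its residues over $x$ with $u$ gives $\sum_{b\in B_x}u_ba_b=0$. As $a\in R^\perp$ was arbitrary, the claim follows.
\end{proof}

\begin{lem}\label{L:StandardOrbit}
If $O$ is standard, then $\cM$ is standard.
\end{lem}

\begin{proof}
Suppose that $O$ is a simplex and $N\geq3$. By Lemma \ref{L:Hecke}, $U=H^{1,0}(X)$. No two points of $O$ are opposite, so each nonempty $B_x$ is a single point $b$, and we are in case (a) of Lemma \ref{L:BadPoints}. By Lemma \ref{L:BaseRel}, $e_b\in R$. So $R=\bC^\Sigma$, and $\cM$ is a component of a stratum.

Otherwise $O$ is a cross-polytope. The map $v\mapsto-v$ commutes with $G$, so it defines an involution $\iota$ of $X$. By Lemma \ref{L:Hecke}, $U$ is the space of all anti-invariant holomorphic forms. If $b\in B_x$ is not fixed by $\iota$, then we are in case (a) with $B_x=\{b,\iota b\}$. By Lemma \ref{L:BaseRel}, $e_b-e_{\iota b}\in R$. So $R$ contains all odd functions, and Lemma \ref{L:Involution} applies.
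\end{proof}

\begin{lem}\label{L:BasePoints}
If $B$ is nonempty, then $O$ is standard.
\end{lem}

\begin{proof}
Let $b\in B_x$. Suppose first that we are in case (b) of Lemma \ref{L:BadPoints}, so that $g_x$ is the reflection negating $v$. Consider the values of $\sqrt{f-x}\cdot\omega/df$ on $f^{-1}(s)$. As $s\to x$, they converge to a vector of $V$ that is negated by $g_x$, and hence to a multiple of $v$. Its entries on the sheets that $g_x$ moves are nonzero multiples of the values of $\omega$ at the ramification points over $x$. So $\omega$ vanishes at all of these points or at none. It vanishes at $b$, so they all lie in $B_x=\{b\}$. Thus $g_x$ moves only $\pm v$, and all other points of $O$ are orthogonal to $v$. By transitivity, $O$ is a cross-polytope.

Suppose now that we are in case (a). By Lemma \ref{L:BaseRel}, there is a function $c\in R$ whose support is exactly $B_x$. Extend $f\omega$ to a local section of $U_0$. By Lemma \ref{L:Fibers}, this section vanishes to full order at the constant zeros. So Lemma \ref{L:Rauch}(2) gives $\eta\in U$ that equals $-c_b\,df\neq0$ at $b$. In particular, $\eta/\omega$ has a pole at $b$.

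Use $y=f-x$ as a coordinate at each $b'\in B_x$. Let $m\geq1$ be the largest order of a pole of $\eta/\omega$ on $B_x$, and let $\lambda_{b'}$ be the coefficient of $y^{-m}$ at $b'$. Let $a$ be a function on $O$ that annihilates $V\oplus\bC$. Extended by zero on $B$, it lies in $R^\perp$. Set $\sigma:=s-x$. Near $b'$ we have $\xi_{a,s}=\big(\frac{a_{b'}}{y-\sigma}+O(1)\big)dy$. By Lemma \ref{L:Rauch}(1), as $\sigma\to0$,
\[ 0=\sum_{b'\in B_x}c_{b'}\Res_{b'}\frac{\eta\,\xi_{a,s}}{(y-\sigma)\,\omega}=m\sigma^{-m-1}\sum_{b'\in B_x}c_{b'}\lambda_{b'}a_{b'}+O(\sigma^{-m}). \]
So the last sum vanishes for all such $a$. In other words, $V\oplus\bC$ contains a nonzero function supported on $B_x\subseteq\{v,-v\}$.

If its support is a single point, then by transitivity $V\oplus\bC$ contains every function, and $O$ is a simplex. Otherwise $O=-O$ and the functions in $V$ are odd. We may assume that $N>2$, since every two-point orbit is standard. Evaluating on another opposite pair shows that our function has no constant part. So $e_v-e_{-v}\in V$, and by transitivity $O$ is a cross-polytope.
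\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Reflection}:]
The three claims are Lemmas \ref{L:BadPoints}, \ref{L:StandardOrbit}, and \ref{L:BasePoints}.
\end{proof}

\section{Counting reflections and the proof of Theorem \ref{T:Lines}}

We keep the notation of Section \ref{S:Pencils} and suppose that $O$ is not standard. By Proposition \ref{P:Reflection}, $B$ is empty. So $\omega$ has $N=2g-2$ simple zeros and $\cM$ has rel $D$.

Let $g_1,\dots,g_m$ be the nontrivial local monodromies. They are reflections that generate $G$ and have product one. Let $\tau_j$ be the proportion of points of $O$ that $g_j$ moves. By the Riemann-Hurwitz formula, $2g-2=-2N+\frac N2\sum_j\tau_j$.

Give $\bP^1$ a cell structure whose vertices are the $m$ critical values, and lift it to $X$. The image of $\Pi$ on cellular cochains has Euler characteristic $m(D-1)+(2-m)D=2D-m$, and it has no cohomology in degrees $0$ and $2$ (compare \cite[Section 2]{Ap2}). By Lemma \ref{L:Hecke}, its first cohomology has dimension $2r$. We conclude that
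\begin{equation}\label{E:Count}
\sum_{j=1}^m\tau_j=6\qquad\text{and}\qquad m=2D+2r\geq2D+4.
\end{equation}
In particular, the mean of the $\tau_j$ is at most $\frac{3}{D+2}$.

\begin{lem}\label{L:Irreducible}
The reflection group $G$ acts irreducibly on $V$.
\end{lem}

\begin{proof}
Write $V=\bigoplus V_i$, $G=\prod G_i$, and $O=\prod O_i$, where $G_i$ is an irreducible reflection group on $V_i$. If the $V_i$-component of $\omega$ were zero, then $\omega$ would descend to the quotient of $X$ that forgets $O_i$. This contradicts primitivity. So the cover of $\bP^1$ with fiber $O_i$ carries a nonzero holomorphic form. By the Riemann-Hurwitz formula, the reflections $g_j\in G_i$ contribute at least $4$ to $\sum\tau_j$. By Equation \ref{E:Count}, there is only one factor.
\end{proof}

\begin{prop}\label{P:Orbits}
We have $r=2$, and $O$ is either a regular hexagon or a cube.
\end{prop}

\begin{proof}
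We use the classification of finite reflection groups \cite{Hu}. Fix $v\in O$. Its stabilizer is a proper parabolic subgroup, and $\tau_j$ is the proportion of conjugates of $g_j$ that do not fix $v$. If $G$ has two conjugacy classes of reflections, then each occurs a positive even number of times among the $g_j$. This is because $G$ has a character that is $-1$ on one class and $1$ on the other. Since $O$ is not standard, $D\geq2$.

\emph{Dihedral groups.} Here $m\geq8$. If $v$ lies on no mirror, then $\sum\tau_j=m>6$. So $O$ is a regular $\ell$-gon, and $\ell\geq5$ since $O$ is not standard. If $\ell$ is odd, then $\tau_j\geq\frac45>\frac34$. If $\ell$ is even, then the two classes have $\tau_j=1$ and $\tau_j=1-\frac2\ell\geq\frac23$. So $\sum\tau_j\geq2+\frac23(m-2)\geq6$. Equality forces $\ell=6$ and $m=8$, and hence $r=2$.

\emph{Type $A$, with $D\geq3$.} Since $O$ is not a simplex, at least $2(D-1)$ pairs of the $D+1$ coordinates of $v$ are unequal. So $\tau_j\geq\frac{4(D-1)}{D(D+1)}>\frac3{D+2}$, which is impossible.

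\emph{Type $B$ with $D\geq3$, and type $D$ with $D\geq4$.} Let $k$ be the number of nonzero coordinates of $v$. Since $O$ is not standard, $k\geq2$. A reflection in a short root $e_a$ has $\tau_j=k/D$. A reflection in a long root $e_a\pm e_b$ has
\[ \tau_j\geq t(k):=\frac{2k(D-k)+\binom k2}{D(D-1)}, \]
with equality exactly when the nonzero coordinates have equal absolute values. The function $t$ is concave, $t(D)=\frac12$, and $t(2)=\frac{4D-7}{D(D-1)}$. Note that $t(2)$ exceeds both $\frac2D$ and $\frac3{D+2}$. There are four cases.
\begin{itemize}
\item Suppose that $k=2$. The long reflections map to transpositions that generate the symmetric group $S_D$ and have product one. By the Riemann-Hurwitz formula there are at least $2D-2$ of them. Hence $\sum\tau_j\geq(2D-2)\,t(2)+6\cdot\frac2D=8-\frac2D>6$.
\item Suppose that $k\geq3$ and $D\geq5$. Then every $\tau_j$ exceeds $\frac3{D+2}$.
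\item Suppose that $k\geq3$ and $D=4$. Then every $\tau_j$ is at least $\frac12$, so all must equal $\frac12$. This forces $G$ to have type $D_4$ and $v$ to be a multiple of $(\pm1,\pm1,\pm1,\pm1)$. But then $O$ is a cross-polytope.
\item Suppose that $k=D=3$. Then $m\geq10$ and $\sum\tau_j\geq2+\frac12(m-2)\geq6$. Equality forces $O$ to be a cube and $m=10$, and hence $r=2$.
\end{itemize}

\emph{Type $F_4$.} Each class contains $12$ reflections. A proper parabolic subgroup contains at most $6$ from each class and at most $9$ in all. So the mean of the $\tau_j$ exceeds $\frac12=\frac3{D+2}$.

\emph{Types $H$ and $E$.} All reflections are conjugate, and the following table shows that $\tau_j>\frac3{D+2}$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccccc}
 & H_3 & H_4 & E_6 & E_7 & E_8\\ \hline
\text{reflections in $G$} & 15 & 60 & 36 & 63 & 120\\
\text{most reflections in a proper parabolic} & 5 & 15 & 20 & 36 & 63\\
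\text{lower bound for $\tau_j$} & \frac23 & \frac34 & \frac49 & \frac37 & \frac{19}{40}\\
3/(D+2) & \frac35 & \frac12 & \frac38 & \frac13 & \frac3{10}
\end{array}
\]
This exhausts the irreducible finite reflection groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Lines}:]
By Lemma \ref{L:Primitive} and Theorem \ref{T:Main}, we may assume that $\cM$ is primitive, that $\delta(\cM)=1$, and that the fibers are lines. If $O$ is standard, then so is $\cM$, by Proposition \ref{P:Reflection}. Otherwise, by Proposition \ref{P:Orbits}, $\cM$ has rank two and $(N,D)$ is $(6,2)$ or $(8,3)$. In these cases $\cM$ has rel $D$ and lies in $\cH(1^N)$.
\end{proof}

\end{document}
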